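\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{The simultaneous approximation constant\\ in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $C_n$ be the best constant in Dirichlet's theorem on simultaneous
approximation to $n$ real numbers. We construct increasing sequences of
lattices, each of which almost tiles space by cubes, and deduce that
$C_n\ge\exp(-O(n^{2/3}\log^4n))$. Thus the coefficient $1$ in Dirichlet's
inequality $\max_i\|qx_i\|<q^{-1/n}$ is optimal up to
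$O(n^{-1/3}\log^4n)$.
\end{abstract}

\section{Introduction}
Write $\|\cdot\|$ for the distance to the nearest integer. The
\emph{simultaneous approximation constant} in dimension $n$ is
\[C_n=\sup_{x\in\R^n}\ \liminf_{q\to\infty}\ q\max_{1\le i\le n}\|qx_i\|^n .\]
Dirichlet's theorem gives $C_n\le1$, and Hurwitz's theorem says that
$C_1=1/\sqrt5$. Davenport \cite{Davenport55} proved that
\begin{equation}\label{eq:Davenport}
C_n=1/\Delta_n,
\end{equation}
where $\Delta_n$ is the infimum of the determinants of the lattices in
$\R\times\R^n$ which have no nonzero point $(t,y)$ with
$|t|\max_i|y_i|^n<1$.

The classical bounds for $C_n$ are far apart when $n$ is large. Minkowski
showed that $C_n\le(n/(n+1))^n$, and Blichfeldt \cite{Blichfeldt14} and
Spohn \cite{Spohn68} improved this by bounded factors. Lower bounds were
obtained from number fields of degree $n+1$ by Furtw\"angler
\cite{Furtwangler27} and Cassels \cite{Cassels55}, and were refined by
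Cusick \cite{Cusick80} and Krass \cite{Krass85}. These bounds have the
square root of a discriminant in the denominator, and they decay at least
exponentially in $n$. They leave open the basic problem of whether $C_n$
itself decays exponentially. Equivalently, is there an absolute constant
$c<1$ such that $\max_i\|qx_i\|<cq^{-1/n}$ has infinitely many solutions
for every $n$ and every $x\in\R^n$?

We answer this in the negative, with the following estimate.

\begin{thm}[=Theorem \ref{thm:main}]
There is an absolute constant $C$ such that
\[C_n\ge\exp\bigl(-Cn^{2/3}\log^4n\bigr)\qquad(n\ge2).\]
In particular, $C_n^{1/n}=1-O(n^{-1/3}\log^4n)$.
\end{thm}

A lattice with a triangular basis tiles space by boxes, and by Haj\'os's
theorem \cite{Hajos42} every lattice tiling by boxes arises in this way.
Our starting point is that one lattice can be triangular for many
orderings of the coordinates, with a different box for each ordering. By
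varying the ordering, and occasionally refining the lattice, we make the
box follow a shrinking cube.

\bigbreak

Section 2 carries out this plan. We solve a combinatorial problem on
weighted graphs (Proposition \ref{prop:network}) and turn the solution
into an increasing sequence of lattices (Theorem \ref{thm:chain}). In
Section 3 we assemble such a sequence into a single lattice, to which
(\ref{eq:Davenport}) applies. We do not determine the order of magnitude
of $\log(1/C_n)$. Proposition \ref{prop:limit} shows that increasing
sequences of triangular lattices cannot bring the exponent $2/3$ below
$1/3$.

\subsection{Notation}
We write $|\cdot|$ for the Euclidean norm of a vector and the Frobenius
norm of a matrix, and $|\cdot|_\infty$ for the maximum norm. Vectors are
columns. The symbol $[S]$ is $1$ if the statement $S$ holds and $0$
otherwise. All implied constants are absolute.

For a lattice $M\subset\R^e$, let $M^*$ be its dual and let $\mu(M)$ be the
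minimum of $|y|_\infty$ over $y\in M\setminus\{0\}$. Minkowski's theorem
gives $\det M\ge\mu(M)^e$.

Besides (\ref{eq:Davenport}), Minkowski's theorem and Mahler's compactness
theorem, we use two known results. By Ingham \cite{Ingham37}, the interval
$[Z,Z+Z^{2/3}]$ contains a prime for every sufficiently large $Z$. By
Banaszczyk \cite{Banaszczyk93}, every point of $\R^e$ is within Euclidean
distance $e/\mu(M)$ of $M^*$.

\section{Increasing sequences of lattices}
The goal of this section is Theorem \ref{thm:chain}. The vertices of the
graphs below will become coordinates, and their loads will govern the
sides of the boxes.

\subsection{Networks}
\begin{defn}
A \emph{network} consists of a finite graph without loops (multiple edges
are allowed), a weight $w_e\ge1$ on each edge $e$, and a total order on
the vertices for each real $t\ge0$. At time $t$, every edge gives its
weight to its lower endpoint. The total weight given to a vertex $u$ is
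its \emph{load} $\ell_u(t)$.

We say that $u$ has \emph{error at most $\eps_u$} if there is a
nondecreasing function $b_u\colon[0,\infty)\to\R$, any two distinct values
of which differ by at least $1$, such that
\begin{equation}\label{eq:error}
\bigl|\ell_u(t)-b_u(t)+4t\bigr|\le\eps_u\qquad(t\ge0).
\end{equation}
\end{defn}

If $\ell_u$ stays within $\eps$ of a constant, then $u$ has error at most
$\eps+1$, as we see by taking $b_u(t)=\lfloor4t\rfloor+\mathrm{const}$. We
need the average error to be much smaller than $1$.

\begin{prop}\label{prop:network}
For every $n\ge2$ there is a network with $n$ vertices and $O(n^{4/3})$
edges whose errors satisfy
\[\max_u\eps_u=O(\log^3n),\qquad\sum_u\eps_u=O(n^{2/3}\log^3n).\]
\end{prop}

The proof occupies \ref{subsec:construction} and \ref{subsec:loads}. It
uses the following functions. Let $j\ge1$ and $m=2^j$. For $t\ge0$, write
$\lfloor mt\rfloor=qm+k$ with $0\le k<m$, and put
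\[\sigma_j(t)=\begin{cases}2k&(k<m/2),\\2m-1-2k&(k\ge m/2),\end{cases}
\qquad\theta_j(t)=\frac{\sigma_j(t)+1/2}{m}.\]
Thus $\sigma_j$ runs up through the even numbers below $m$ and comes back
through the odd ones. For integers $1\le s\le m$ and $0\le\sigma\le m$, put
\[D_s(\sigma)=2(-1)^\sigma\Bigl([s\le\sigma]-\frac\sigma m\Bigr).\]
Finally, following van der Corput \cite{Corput35}, let $s(i)-1$ be the
number obtained by reversing the $j$ binary digits of $i\bmod m$. Then
$s(i)$ has period $m$, and takes each of the values $1,\dots,m$ once in a
period.

\begin{lem}\label{lem:zigzag}
The following statements hold.
\begin{enumerate}
\item $\bigl|\theta_j(t)-2\|t\|\bigr|\le2/m$.
\item For each $s$ there is a nondecreasing function
$\nu_s\colon[0,\infty)\to\Z$ such that
\[\nu_s(t)\equiv[s\le\sigma_j(t)]\pmod2,\qquad
\bigl|D_s(\sigma_j(t))-2\nu_s(t)+4t\bigr|\le4/m.\]
\item For each $\sigma$ and each finite interval $I$ of nonnegative
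integers, we have $\bigl|\sum_{i\in I}D_{s(i)}(\sigma)\bigr|\le4j$.
\end{enumerate}
\end{lem}
\begin{proof}
Statement (1) is immediate. For (2), write $\sigma=\sigma_j(t)$ and put
\[\nu_s(t)=\begin{cases}2q+[s\le\sigma]&(k<m/2),\\
2q+2-[s\le\sigma]&(k\ge m/2).\end{cases}\]
This function is nondecreasing and has the required parity. The difference
$2\nu_s(t)-D_s(\sigma)$ equals $4\lfloor mt\rfloor/m$ in the first case,
and $(4\lfloor mt\rfloor+2)/m$ in the second.

For (3), note that the sum over a full period vanishes. An interval
$[0,i_0)$ with $i_0<m$ is a disjoint union of at most $j$ blocks of the
form $[b2^a,(b+1)2^a)$. On such a block, $s(i)$ runs through the elements
of $\{1,\dots,m\}$ in one residue class modulo $2^{j-a}$. The number of
these which are at most $\sigma$ is within $1$ of $2^a\sigma/m$. Hence
the sum over any initial interval is at most $2j$ in absolute value, and
(3) follows.
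\end{proof}

\subsection{Construction of a network}\label{subsec:construction}
Fix an integer $J\ge1$, and put
\begin{gather*}
A=134J,\qquad X=J(A+2),\\
a_j=1+(J-j)(A+2),\qquad Y_j=3X(J+1-j).
\end{gather*}
The vertices will be points $(x,y)$ of the plane with $0<|x|\le X$. The
half planes $x<0$ and $x>0$ are called the two \emph{sides}. There are $J$
levels $j=1,\dots,J$. When discussing level $j$ we write $m=2^j$, and use
the corresponding functions $D_s$ and $s(i)$.

\medskip\noindent\emph{Lines.}
The \emph{lines of level $j$} are
\[y=y_0+\frac sm\,x\qquad
\bigl(y_0\in m^{-2}\Z\cap[-Y_j,Y_j),\quad s=1,\dots,m\bigr).\]
We call $s$ the \emph{index} of the line. The line is \emph{branching} if
$y_0\in[-Y_{j+1},Y_{j+1})$; this never happens for $j=J$. A branching line
has eight \emph{children}. They are the lines of level $j+1$ with index
$2s-1$ or $2s$ and intercept $y_0+i/(4m^2)$, where $0\le i\le3$. Every line
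of level at least $2$ has exactly one parent.

\medskip\noindent\emph{Vertices.}
The points where the lines of level $j$ meet $|x|=a_j$ are the \emph{inner
ports} of level $j$. The points where they meet $|x|=a_j+A+1$ are the
\emph{outer ports}. The \emph{regular vertices} of level $j$ are the points
$u=(x,y)$ with
\[|x|=a_j+\frac im\quad(i=1,\dots,Am),\qquad
y\in m^{-2}\Z,\qquad|y|\le Y_{j+1}+X.\]
Such a vertex receives the \emph{label} $s_u=s(i)$.

Since $Y_j=Y_{j+1}+3X$, each regular vertex of level $j$ lies on exactly
one line of level $j$ of each index. On either side, the regular vertices
of level $j$ on a given line of level $j$ correspond to an interval of
values of $i$, possibly empty. For a branching line this interval is all
of $\{1,\dots,Am\}$, so every label occurs $A$ times.

\medskip\noindent\emph{Edges.}
On each side, join the consecutive vertices of level $j$ on each line of
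level $j$. This gives a \emph{path} from an inner port to an outer port.
If the line is not branching, join its two inner ports by an edge, called
a \emph{bridge}. If it is branching, then on each side join its inner port
to the outer port of each child by an edge, called a \emph{link}.

\medskip\noindent\emph{Weights.}
We define the weights by descending induction on the level, in such a way
that the outermost edge of every path has weight in $[2J,18J]$.

A bridge has weight $10J$. A link has the weight of the outermost edge of
the path of the child to which it leads.

Now consider a path on a line of level $j$. Its innermost edge receives
the weight $S$, where $S=10J$ if the line is not branching, and otherwise
$S$ is the sum of the weights of its eight links on that side. In the
latter case $16J\le S\le144J$. In both cases, put
\[\beta=(S-10J)/A\in[0,1].\]
For a regular vertex $u=(x,y)$ of level $j$, let $\beta_u$ be the number
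$\beta$ of the path of index $s_u$ through $u$, and set
\[\Phi_u(\sigma)=D_{s_u}(\sigma)+\sgn(x)\,\beta_u\,[s_u\le\sigma].\]
The remaining weights on a path of index $s$ are determined by requiring
\begin{equation}\label{eq:rule}
w_{\mathrm{left}}-w_{\mathrm{right}}=\Phi_u(s)-\Phi_u(s-1)
\end{equation}
at each of its regular vertices $u$. Here $w_{\mathrm{left}}$ and
$w_{\mathrm{right}}$ are the weights of the edges of the path immediately
to the left and to the right of $u$.

Follow the path outwards. On either side, the second term of $\Phi_u$
lowers the weight by $\beta$ at each vertex labelled $s$, and has no effect
elsewhere. These terms alone would bring the weight down from $S$ to
$10J$. By Lemma \ref{lem:zigzag} (3), the accumulated effect of the terms
$D_{s_u}$ is at most $8J$ in absolute value at every point of the path.
Hence all weights lie in $[2J,152J]$, and the outermost one lies in
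$[2J,18J]$. This completes the induction.

\medskip\noindent\emph{Orders.}
The intervals $[a_j-1,a_j+A+1)$ partition $[0,X)$. Put
$\theta(x,t)=\theta_j(t)$ when $|x|$ is in the $j$-th interval. At time
$t$, order the vertices by the height
\[y-\int_0^x\theta(x',t)\,dx',\]
breaking ties by a fixed rule. Suppose that an edge, drawn as a segment,
has slope $\alpha$, and that $\bar\theta$ is the mean of $\theta(\cdot,t)$
over its horizontal extent. Then it gives its weight to its right endpoint
if $\alpha<\bar\theta$, and to its left endpoint if $\alpha>\bar\theta$.

\subsection{Computation of the loads}\label{subsec:loads}
\begin{lem}\label{lem:regular}
A regular vertex of level $j$ has error at most $4/m$.
\end{lem}
\begin{proof}
Such a vertex $u$ has one left edge and one right edge for each index $s$,
and no other edges. An edge of a path of level $j$ and index $s$ gives its
weight to its right endpoint exactly when $s\le\sigma_j(t)$. Summing
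(\ref{eq:rule}) over these $s$, we obtain
\[\ell_u(t)=c_u+\Phi_u(\sigma_j(t))\]
with a constant $c_u$. Put
\[b_u(t)=c_u+2\nu_{s_u}(t)+\sgn(x)\,\beta_u\,[s_u\le\sigma_j(t)].\]
The last term is determined by the parity of $\nu_{s_u}(t)$, and
$\beta_u\le1$. Thus $b_u$ is constant while $\nu_{s_u}$ is constant, and it
increases by at least $1$ when $\nu_{s_u}$ increases. Lemma
\ref{lem:zigzag} (2) gives (\ref{eq:error}) with $\eps_u=4/m$.
\end{proof}

\begin{lem}\label{lem:port}
Every port has error $O(J^3)$.
\end{lem}
\begin{proof}
An outer port of level $1$ has at most two edges, so its load is $O(J)$.
Let $u$ be any other port, and let $j$ be its level. Divide its edges into
bundles, one for each line of level $j$ through $u$. A bundle consists of
an edge of the path on that line, together with the bridge, the eight
links to the children, or the link to the parent. By construction, the
left edges and the right edges of a bundle have the same total weight,
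which is $O(J)$.

For $|x|\le X$, a line of level $i$ and a child of it differ in height by at
most $4^{-i}+X2^{-i-1}\le X2^{-i}$. A link has horizontal length $1$, so its
slope is within $X2^{-i}$ of the slope of the parent. Consequently, if a
bundle at $u$ belongs to a line of slope $\alpha$, then all its edges have
slope within $(2X+1)/m$ of $\alpha$. Over these edges, $\theta(\cdot,t)$
takes only values $\theta_i(t)$ with $i\ge j-1$, and these are within $4/m$
of $2\|t\|$.

If $\bigl|\alpha-2\|t\|\bigr|>3X/m$, it follows that the edges of the bundle
all give their weights to the right, or all give them to the left. The
contribution to $\ell_u(t)$ is the same in the two cases. At any time, at
most $6X+1$ bundles fail this inequality. Hence $\ell_u$ stays within
$O(XJ)=O(J^3)$ of a constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:network}]
The number of regular vertices of level $j$ is $\asymp J^3(J+1-j)8^j$, and
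the number of ports of level $j$ is $O(J^2(J+1-j)4^j)$. So the network has
$n_J\asymp J^38^J$ vertices. All degrees are $O(2^J)$, which gives
$O(n_J^{4/3})$ edges. By Lemmas \ref{lem:regular} and \ref{lem:port}, each
error is $O(J^3)$, and the sum of the errors is
\[O(J^54^J)=O(n_J^{2/3}J^3).\]

Since $n_{J+1}/n_J$ is bounded, the greedy algorithm writes any $n$ as
$c_0+\sum_Jc_Jn_J$ with bounded nonnegative integers $c_0,c_1,\dots$. Take
the disjoint union of $c_J$ copies of the $J$-th network, for all $J$, and
of $c_0$ isolated vertices. Concatenating the orders, we obtain the
required network.
\end{proof}

\subsection{From networks to lattices}
\begin{defn}
A lattice in $\R^n$ is \emph{triangular with diagonal $(d_u)$} if there are
a total order on the coordinates and a basis $(v_u)$ of the lattice such
that the $u$-th coordinate of $v_u$ is $d_u>0$ and all higher coordinates of
$v_u$ vanish.
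\end{defn}

In such a lattice $\Lambda$, if $u$ is the highest coordinate with
$y_u\ne0$, then $y_u\in d_u\Z$. Thus $\mu(\Lambda)\ge\min d_u$. Also
$\det\Lambda=\prod d_u$, and every point of $\R^n$ is within $\max d_u$ of
$\Lambda$ in the maximum norm.

\begin{thm}\label{thm:chain}
Let $n$ be sufficiently large and $\delta>0$. There are triangular lattices
$\Lambda_0\subset\Lambda_1\subset\cdots$ in $\R^n$, with diagonals
$(d_u(k))$, such that every quotient $\Lambda_{k+1}/\Lambda_k$ is cyclic
and
\[0\le\log d_u(k)+k\delta\le O(\log^4n),\qquad
\det\Lambda_k\le e^{K-nk\delta}\]
for all $u$ and $k$, where $K=O(n^{2/3}\log^4n)$.
\end{thm}

The lattices will be defined by congruences along the edges of a graph.
Such lattices are known as modules of generalized splines, and their
triangular bases as flow-up bases; see Gilbert, Tymoczko and Viel
\cite{GTV16}.

\begin{proof}
Take the network of Proposition \ref{prop:network}, and put $W=15\log n$
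and $t_k=k\delta/(4W)$. By Ingham's theorem, the interval
$[Z,Ze^{1/n^2}]$ contains more than $n^2$ primes whenever $Z\ge n^{14}$.
We can therefore assign distinct primes $p_e$ to the edges so that
$|\log p_e-Ww_e|\le n^{-2}$.

Next we choose positive integers $m_u(k)$ with $m_u(0)=1$ and
\[\bigl|\log m_u(k)-W(b_u(t_k)-b_u(0))\bigr|\le n^{-2}.\]
If $b_u(t_{k+1})=b_u(t_k)$, we put $m_u(k+1)=m_u(k)$. Otherwise $b_u$ has
increased by at least $1$, and we can take $m_u(k+1)/m_u(k)$ to be a prime.
We choose the primes used at the same step to be distinct from each other
and from all $p_e$.

Let $\Lambda_k'$ be the set of $y\in\prod_um_u(k)^{-1}\Z$ satisfying
\[y_a\equiv y_b\pmod{p_e}\]
for every edge $e$, where $a$ and $b$ are the endpoints of $e$. The
congruences make sense because the denominators are prime to $p_e$. These
lattices increase with $k$. The quotient $\Lambda'_{k+1}/\Lambda'_k$ embeds
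in a product of groups of distinct prime orders, so it is cyclic. As the
$p_e$ are distinct, $\det\Lambda_k'=\prod_ep_e/\prod_um_u(k)$.

Order the coordinates as at time $t_k$. Let $d_u'(k)$ be $m_u(k)^{-1}$ times
the product of the $p_e$ over the edges whose lower endpoint is $u$. If
$y\in\Lambda_k'$ vanishes above $u$, then $y_u\in d_u'(k)\Z$. Being
rational, $\Lambda_k'$ has a triangular basis for this order, and its
diagonal entries are positive multiples of the $d_u'(k)$. Since
$\prod_ud_u'(k)=\det\Lambda_k'$, they are equal to the $d_u'(k)$.

Put $\eps_u'=W\eps_u+(1+\deg u)n^{-2}$. By (\ref{eq:error}),
\[\bigl|\log d_u'(k)-Wb_u(0)+k\delta\bigr|\le\eps_u'.\]
Obtain $\Lambda_k$ from $\Lambda_k'$ by multiplying the $u$-th coordinate by
$\exp(\eps_u'-Wb_u(0))$, which does not depend on $k$. Then
$0\le\log d_u(k)+k\delta\le2\eps_u'$, and we may take $K=2\sum_u\eps_u'$.
\end{proof}

\subsection{A limitation of triangular lattices}
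The following observation is not used in the sequel. It shows that a loss
of a power of $n$ in Theorem \ref{thm:chain} is unavoidable.

\begin{prop}\label{prop:limit}
Let $\Lambda_0\subset\Lambda_1\subset\cdots$ be triangular lattices in
$\R^n$ with $d_u(k)\ge e^{-k\delta}$ and
$\det\Lambda_k\le e^{K-nk\delta}$, where $\delta>0$. Then
$K+n\delta\ge n^{1/3}/30$.
\end{prop}
\begin{proof}
Put $K_1=K+n\delta$, and choose $k$ so that $\eps=k\delta$ lies in
$[6K_1/n,7K_1/n]$. For each $i=0,1,2$, at most $K/\eps\le n/6$ coordinates
satisfy $d_u(ik)\ge e^{-(i-1)\eps}$. So there are at least $n/2$
coordinates $u$ for which $d_u(0)$, $d_u(k)$ and $d_u(2k)$ are distinct.

Two of the three orders agree on a set $S$ of at least $(n/2)^{1/3}$ of
these coordinates, by a lemma of Beame and Huynh-Ngoc \cite{BH08}. (For
each pair of orders, record the length of the longest common chain ending
at $u$. The resulting triple determines $u$.)

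Let $\lambda=e^{-2\eps}$. Suppose that a nonzero $y\in\Lambda_0$ satisfies
$|y_u|<2\lambda$ for $u\in S$ and $|y_u|<\lambda$ for $u\notin S$. In each of
the two orders, the highest nonzero coordinate of $y$ belongs to $S$, and
its absolute value is the corresponding diagonal entry. It is therefore
the same coordinate for both orders, which is a contradiction. Minkowski's
theorem now gives $2^{\#S}\lambda^n\le e^K$. Hence
$(n/2)^{1/3}\log2\le15K_1$.
\end{proof}

\section{The lower bound for the approximation constant}
We now construct a lattice in $\R\times\R^d$ which has a sequence of
projections to $\R^d$ close to a prescribed increasing sequence of
lattices. Each passage to the next projection causes a linear distortion.
We add some coordinates to make these distortions very small, and one more
coordinate to prevent them from accumulating.

\subsection{Three lemmas}
\begin{defn}
A \emph{marking} of an inclusion of lattices $M\subset M'$ is a pair
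$(\zeta,\psi)\in M'\times M^*$ with $\psi\cdot\zeta=1/[M':M]$.
\end{defn}

Given a marking, the order of $\zeta$ modulo $M$ is at least $[M':M]$, so
that $M'=M+\Z\zeta$.

For a lattice $L\subset\R^d$, a vector $\chi\in\R^d$ and $Q>0$, put
\[\Gamma(L,\chi,Q)=\{(t,y)\in\R\times L\mid t/Q\equiv\chi\cdot y\bmod\Z\}.\]
This is a lattice of determinant $Q\det L$. The first lemma is a form of
the familiar passage between the lattices attached to two consecutive
rational approximations (compare Cheung and Chevallier \cite{CC16}).

\begin{lem}\label{lem:step}
Let $(\zeta,\psi)$ be a marking of $L\subset L'$ with $\chi\cdot\zeta<1$. Put
\[\xi=\frac{\zeta}{1-\chi\cdot\zeta},\qquad h=I+\xi\chi^\T,\qquad
Q'=Q\,[L':L]\,(1-\chi\cdot\zeta).\]
Then the shear $(t,y)\mapsto(t,y+t\xi/Q)$ maps $\Gamma(L,\chi,Q)$ onto
$\Gamma(hL',\psi,Q')$.
\end{lem}
\begin{proof}
We have $h\zeta=\xi$ and $\psi\cdot\xi=Q/Q'$. Let $y\in L$ and
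$t/Q=\chi\cdot y+a$ with $a\in\Z$. Then $y'=y+t\xi/Q$ equals
$h(y+a\zeta)\in hL'$, and $\psi\cdot y'\equiv t/Q'\bmod\Z$. So the image is
contained in $\Gamma(hL',\psi,Q')$. Since $\det h=(1-\chi\cdot\zeta)^{-1}$,
the two lattices have the same determinant.
\end{proof}

For a lattice $M\subset\R^e$, a vector $c\in\R^e$ and $s>0$, put
\[M(c,s)=\{(y,z)\in M\times\R\mid c\cdot y+z\in s\Z\}.\]
Its determinant is $s\det M$, and $\mu(M(c,s))\ge\min(\mu(M),s)$. If
$(\zeta,\psi)$ is a marking of $M\subset M'$, then
\begin{equation}\label{eq:extend}
\bigl((\zeta,-c\cdot\zeta),\,(\psi,0)\bigr)
\end{equation}
is a marking of $M(c,s)\subset M'(c,s)$. By refining the new coordinate at
the same time, we can obtain a marking whose second vector is short when
$s$ is large.

\begin{lem}\label{lem:refine}
Let $M\subset M'=M+\Z\zeta$ be lattices in $\R^e$ with $[M':M]=q$. Let
$c,c^\circ\in\R^e$, and let $s'=s/a$ with $s>0$ and a positive integer $a$.
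Then there is $c'$ with $|c'-c^\circ|\le es'/\mu(M')$ such that
$M(c,s)\subset M'(c',s')$ and this inclusion has the marking
\[\bigl((\zeta,\,s'/q-c\cdot\zeta),\ s^{-1}(c,1)\bigr).\]
\end{lem}
\begin{proof}
The vectors $\eta\in M^*$ with $\eta\cdot\zeta\equiv1/q\bmod\Z$ form a coset
of $(M')^*$. By Banaszczyk's theorem, we can choose one for which
$c'=c-s'\eta$ satisfies the required bound. The inclusion holds because
$\eta\in M^*$ and $s\in s'\Z$, and its index is $qa$. The first of the two
displayed vectors lies in $M'(c',s')$, because
$s'/q-s'\eta\cdot\zeta\in s'\Z$. The second lies in $M(c,s)^*$. Their inner
product is $1/(qa)$.
\end{proof}

We call $c^\circ$ the \emph{target} of the refinement. The last lemma tells
us how to choose it in order to correct a given distortion.

\begin{lem}\label{lem:correct}
Let $d$ be sufficiently large, and let $E$ be a real $d\times d$ matrix of
trace $0$. There is $c^\circ\in\R^{d-1}$ with $|c^\circ|\le48d$ and the
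following property. If $|c-c^\circ|\le2d$ and $\phi=(c,1)$, then some vector
$v$ orthogonal to $\phi$ satisfies
\[|v\phi^\T|\le|E|,\qquad|E+v\phi^\T|\le(1-d^{-7})|E|.\]
\end{lem}
\begin{proof}
Some entry of $E$ has absolute value at least $|E|/d$. As the trace is $0$,
there are $a\ne b$ such that $E_{ba}$ or $E_{bb}-E_{aa}$ has absolute value
at least $|E|/d$. Both numbers occur as coefficients of the polynomial
\[p(c)=\phi_a(E\phi)_b-\phi_b(E\phi)_a\qquad(\phi=(c,1)),\]
which has degree at most $2$.

Let $S$ be the maximum of $|p|$ on the ball $|c|\le50d$. On this ball, the
homogeneous parts of $p$ of degrees $0$, $1$ and $2$ are bounded by $S$, $S$
and $2S$. It follows that all coefficients of $p$ are at most $S$ in
absolute value, and that $|\nabla p|\le S/(10d)$ on the ball. In particular
$S\ge|E|/d$. Choose $c^\circ$ with $|c^\circ|\le48d$ within $2d$ of a point
where the maximum is attained. Then $|p(c)|\ge|E|/(2d)$ whenever
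$|c-c^\circ|\le2d$.

For such $c$, let $f$ be the component of $E\phi$ orthogonal to $\phi$, and
put $v=-f/|\phi|^2$. Then
\[|E+v\phi^\T|^2=|E|^2-|v\phi^\T|^2,\qquad
|v\phi^\T|=\frac{|\phi\wedge E\phi|}{|\phi|^2}\ge\frac{|E|}{2d\,(51d)^2}.\]
The two assertions follow for large $d$.
\end{proof}

\subsection{Auxiliary coordinates}\label{subsec:aux}
Let $d$ be large, and put
\begin{gather*}
\delta=d^{-1/3},\qquad r=\lceil\delta^{-1}\log^5d\rceil,\qquad n=d-r-1,\\
\lambda_k=e^{-k\delta},\qquad N=e^{r\delta},\qquad H=\exp(\log^4d).
\end{gather*}
Note that $N$ exceeds any fixed power of $H$ when $d$ is large. Let
$\Lambda_k\subset\R^n$ be the lattices of Theorem \ref{thm:chain}. Every
point of $\R^n$ is within $H^{O(1)}\lambda_k$ of $\Lambda_k$. In particular,
$\Lambda_{k+1}/\Lambda_k$ has a generator of length at most
$H^{O(1)}\lambda_k$.

We first define lattices
\[M_k=\{(y,z)\in\Lambda_k\times\R^r\mid
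c_i\cdot y+z_i\in s_i\Z\ \text{ for }1\le i\le r\},\]
where $c_i\in\R^n$ and $s_i>0$ vary with $k$. For $k=0$, take $c_i=0$ and
$s_i=\lambda_{i-r}$. In passing from $k$ to $k+1$, change only the pair
$(c_i,s_i)$ with $i\equiv k+1\bmod r$. To do so, apply Lemma
\ref{lem:refine} to $\Lambda_k\subset\Lambda_{k+1}$, with a generator as
above, the target $0$, and $a=\lfloor s_i/\lambda_{k+1}\rfloor$. The new
values satisfy $\lambda_{k+1}\le s_i<2\lambda_{k+1}$ and $|c_i|\le2d$. By
(\ref{eq:extend}), the marking extends over the other $r-1$ coordinates to
a marking of $M_k\subset M_{k+1}$.

Next we define
\[P_k=M_k(c,s)\subset\R^d,\]
starting with $c=0$ and $s=1$. Call $k$ \emph{special} if $2r$ divides
$k+1$. If $k$ is not special, keep $(c,s)$ in passing to $k+1$, and use the
marking (\ref{eq:extend}). If $k$ is special, apply Lemma \ref{lem:refine}
to $M_k\subset M_{k+1}$, with the generator from its marking,
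$a=\lfloor s/\lambda_{k+1}\rfloor$, and a target $c^\circ$ with
$|c^\circ|\le48d$. The new values satisfy
$\lambda_{k+1}\le s<2\lambda_{k+1}$ and $|c-c^\circ|\le2d$. These targets will
be chosen in \ref{subsec:main}.

\begin{prop}\label{prop:model}
There is $K'=O(d^{2/3}\log^4d)$ such that the following hold for all $k$,
uniformly in the choice of the targets.
\begin{enumerate}
\item We have $\mu(P_k)\ge\lambda_k$, $\det P_k\le e^{K'}\lambda_k^d$ and
$N/2\le[P_{k+1}:P_k]\le e^{K'+d\delta}$.
\item The marking $(\zeta_k,\psi_k)$ of $P_k\subset P_{k+1}$ satisfies
\[|\zeta_k|\le H^{O(1)}\lambda_k,\qquad|\psi_k|\le H^{O(1)}/(N\lambda_k).\]
\item Let $k$ be special, $P_k=M_k(c,s)$ and $\phi=(c,1)$. For every $v$
orthogonal to $\phi$, there is a matrix $U$ with $UP_k=P_k$ and
\[|U-I-v\phi^\T|\le H^{O(1)}/N.\]
\end{enumerate}
\end{prop}
\begin{proof}
At stage $k$ we have $\lambda_k\le s_i\le2N\lambda_k$ and
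$\lambda_k\le s\le2N^2\lambda_k$. The number $s_i$ which is about to be
changed is at least $N\lambda_{k+1}$. If $k$ is special, then
$s\ge N^2\lambda_{k+1}$.

This gives the bounds for $\mu(P_k)$ and $\det P_k$, with
\[K'=K+r\log(2N)+\log(2N^2)=K+O(d^{1/3}\log^{10}d),\]
and the lower bound for the index. The upper bound for the index follows
from $\det P_{k+1}\ge\lambda_{k+1}^d$. Statement (2) follows from the
explicit formulas for the markings, since $|c_i|\le2d$ and $|c|\le50d$.

For (3), note that every point of $\R^{d-1}$ is within
$H^{O(1)}N\lambda_k$ of $M_k$. The points of $P_k$ orthogonal to $\phi$ are
the $(y,-c\cdot y)$ with $y\in M_k$. Hence one of them, say $w$, satisfies
$|w-sv|\le H^{O(1)}N\lambda_k$. Put $U=I+s^{-1}w\phi^\T$. Since
$s^{-1}\phi\in P_k^*$, both $U$ and $U^{-1}=I-s^{-1}w\phi^\T$ preserve $P_k$.
The estimate follows from $s\ge N^2\lambda_{k+1}$.
\end{proof}

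\subsection{The main theorem}\label{subsec:main}
\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that
$C_d\ge\exp(-Cd^{2/3}\log^4d)$ for all $d\ge2$.
\end{thm}
\begin{proof}
Since badly approximable vectors exist in every dimension, we may assume
that $d$ is large. We use the notation of \ref{subsec:aux}, and call a
number or a matrix \emph{negligible} if its norm is at most $H^{O(1)}/N$.

\medskip\noindent\emph{The recursion.}
We construct lattices
\[\Gamma_k=\Gamma(g_kP_k,\chi_k,Q_k),\qquad g_k=\gamma_k(I+E_k),\]
where $\gamma_k>0$, the matrix $E_k$ has trace $0$, and
\begin{equation}\label{eq:frame}
|E_k|\le2N^{-1/2}.
\end{equation}
Begin with $g_0=I$, $\chi_0=0$ and $Q_0=1$. At a special $k$ we first make a
correction, described below, which changes $g_k$ but not $g_kP_k$, and which
selects the target. Then, for every $k$, we apply Lemma \ref{lem:step} to
$g_kP_k\subset g_kP_{k+1}$ with the marking
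$(g_k\zeta_k,(g_k^\T)^{-1}\psi_k)$. This gives a vector $\xi_k$, a matrix
$h_k$ and a number $Q_{k+1}$. We put
\[g_{k+1}=h_kg_k,\qquad\chi_{k+1}=(g_k^\T)^{-1}\psi_k.\]

Suppose inductively that (\ref{eq:frame}) has held so far, and that each
step and each correction has changed $\gamma$ by a factor negligibly
different from $1$. By Proposition \ref{prop:model} (2), the product
$|\chi_k|\,|g_k\zeta_k|$ is negligible. Hence Lemma \ref{lem:step} applies,
and $h_k-I$ is negligible. So the present step also changes $E$ and
$\log\gamma$ by negligible amounts.

\medskip\noindent\emph{The correction.}
We arrange that, immediately after each correction, the matrix $E$
satisfies $|E|\le N^{-1/2}$. We then take as target the vector $c^\circ$
which Lemma \ref{lem:correct} attaches to this $E$.

Let $k$ be special, and let $E$ be the matrix obtained at the previous
correction. At the first special $k$, take $E=0$. There have been at most
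$2r$ steps since then. Thus $E_k-E$ is negligible, and (\ref{eq:frame}) has
remained valid. Write $P_k=M_k(c,s)$ and $\phi=(c,1)$. By the choice of the
previous target, there is $v$ orthogonal to $\phi$ such that
\[|v\phi^\T|\le N^{-1/2},\qquad|E+v\phi^\T|\le(1-d^{-7})N^{-1/2}.\]
(At the first special $k$, take $v=0$.) Replace $g_k$ by $g_kU$, with $U$
from Proposition \ref{prop:model} (3). Since $|Ev\phi^\T|\le1/N$, the matrix
$(I+E_k)U$ differs negligibly from $I+E+v\phi^\T$. Moreover $E+v\phi^\T$ has
trace $0$. So $\log\gamma_k$ changes negligibly, and the new $E_k$ has norm
at most
\[(1-d^{-7})N^{-1/2}+H^{O(1)}/N\le N^{-1/2}.\]
None of the implied constants depends on $k$, and the induction is
complete.

\medskip\noindent\emph{The limit lattice.}
All $\Gamma_k$ have the same determinant $\Delta=Q_k\det(g_kP_k)$. Put
$\rho_k=\gamma_k\lambda_k$, so that $\rho_{k+1}\le2\rho_k$. From
(\ref{eq:frame}) and Proposition \ref{prop:model} we obtain
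\begin{gather*}
\mu(g_kP_k)\ge(1-1/d)\rho_k,\qquad Q_k\rho_k^d\ge\tfrac12e^{-K'}\Delta,\\
4\le Q_{k+1}/Q_k\le2e^{K'+d\delta},\qquad|\xi_k|\le H^{O(1)}\rho_k.
\end{gather*}
Hence the series $x_k=\sum_{j\ge k}\xi_j/Q_j$ converges, and
$|x_k|\le H^B\rho_k/Q_k$ with an absolute constant $B>0$. The image
$\Gamma$ of $\Gamma_k$ under $(t,y)\mapsto(t,y+tx_k)$ is independent of $k$.
It is a lattice of determinant $\Delta$.

Put $T_k=Q_k/(dH^B)$. Let $(t,y)$ be a nonzero point of $\Gamma$ with
$|t|\le T_k$, and write $y=y'+tx_k$ with $(t,y')\in\Gamma_k$. If $y'$ were
$0$, then $t$ would be a multiple of $Q_k$, hence $0$. So $y'\ne0$, and
\begin{equation}\label{eq:far}
|y|_\infty\ge(1-2/d)\rho_k.
\end{equation}
For a point of $\Gamma$ with $|t|>T_0$, choose $k$ with
$T_{k-1}<|t|\le T_k$. Then (\ref{eq:far}) gives
\begin{equation}\label{eq:star}
|t|\,|y|_\infty^d\ge T_{k-1}(1-2/d)^d\rho_k^d\ge\kappa\Delta,
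\end{equation}
where $\kappa=\exp\bigl(-2K'-d\delta-O(\log H)\bigr)$ is independent of $k$.

Finally, apply to $\Gamma$ the maps $(t,y)\mapsto(R^{-d}t,Ry)$ with
$R\to\infty$. They preserve both the determinant and the function
$|t|\,|y|_\infty^d$. By (\ref{eq:far}) with $k=0$, the images of the nonzero
points with $|t|\le T_0$ tend to infinity uniformly. All other points
satisfy (\ref{eq:star}). So the nonzero points of these lattices avoid a
fixed neighbourhood of the origin. By Mahler's compactness theorem, a
subsequence of the lattices converges to a lattice of determinant $\Delta$.
The limit has no nonzero point in the open set
$|t|\,|y|_\infty^d<\kappa\Delta$. Rescaling $t$, we find that
$\Delta_d\le1/\kappa$. By (\ref{eq:Davenport}),
\[C_d\ge\kappa\ge\exp\bigl(-O(d^{2/3}\log^4d)\bigr).\qedhere\]
\end{proof}

\end{document}
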